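\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rad}{\mathrm{rad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A bounded virial for the radial mass-critical NLS]
{A bounded virial for the radial mass-critical nonlinear Schr\"odinger equation in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Killip, Visan, and Zhang that radial $L^2_x(\R^d)$ solutions of
$iu_t+\Delta u=\pm|u|^{4/d}u$, $d\geq 3$, are global and scatter, provided in the focusing case that their mass lies below
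that of the ground state. The proof is a single monotonicity formula, for a scale-invariant version of the virial that is bounded
in terms of the mass. It uses no concentration compactness, no minimal counterexample, and no regularity bootstrap.
It also gives a spacetime bound that is polynomial in the mass and in the reciprocal of the distance to the threshold.
\end{abstract}

\maketitle

\section{Introduction}

We study complex-valued solutions $u(t,x)$, with $x\in\R^d$ and $d\geq3$, of the mass-critical nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\Delta u=F(u),\qquad F(u):=\mu|u|^{\frac4d}u.
\end{equation}
The sign $\mu=1$ is defocusing and the sign $\mu=-1$ is focusing. The flow preserves the mass
$$
M(u):=\int_{\R^d}|u(t,x)|^2\,dx,
$$
and so does the rescaling $u\mapsto\rho^{d/2}u(\rho^2t,\rho x)$, which carries solutions to solutions.
We first fix our terminology and recall the local theory.

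\begin{definition}[Solution]
A \emph{solution} on an interval $I$ is a function $u$ that belongs to
$C^0_tL^2_x\cap L^{2(d+2)/d}_{t,x}(J\times\R^d)$ for each compact $J\subset I$ and satisfies
$$
u(t)=e^{i(t-t_0)\Delta}u(t_0)-i\int_{t_0}^te^{i(t-s)\Delta}F(u(s))\,ds\qquad\text{for all }t,t_0\in I.
$$
\end{definition}

\begin{definition}[Blowup and scattering]
For an interval $J\subset I$, put
$$
S_J(u):=\int_J\int_{\R^d}|u(t,x)|^{\frac{2(d+2)}d}\,dx\,dt.
$$
The solution \emph{blows up forward in time} if $S_{[t_0,\sup I)}(u)=\infty$ for some $t_0\in I$; backward blowup is defined
symmetrically. A solution on $\R$ \emph{scatters} if $e^{-it\Delta}u(t)$ converges in $L^2_x$ as $t\to+\infty$ and as $t\to-\infty$.
\end{definition}

\begin{theorem}[Local theory, \cite{CW}, {\cite[\S4.7]{Caz}}]\label{T:local}
Each $u_0\in L^2_x(\R^d)$ is the value at $t=0$ of a unique solution $u$ with maximal lifespan $I$. The interval $I$ is open,
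the mass is constant on $I$, and the following hold.
\begin{itemize}
\item If $u_{0,n}\to u_0$ in $L^2_x$ and $J\subset I$ is compact, then the corresponding solutions $u_n$ exist on $J$ for large $n$
and converge to $u$ in $C^0_tL^2_x(J\times\R^d)$.
\item If $S_I(u)<\infty$, then $I=\R$ and $u$ scatters.
\end{itemize}
\end{theorem}

By uniqueness, radial data give radial solutions.

Let $Q$ be the ground state, the positive radial $H^1_x$ solution of $\Delta Q+Q^{1+4/d}=Q$; see \cite{BL,Kwong}.
When $\mu=-1$, the solution $e^{it}Q$ does not scatter, so the mass has to be restricted. We measure the distance to the threshold by
\begin{equation}\label{delta}
\delta(M):=\begin{cases}1&\text{if }\mu=1,\\ 1-\bigl(M/M(Q)\bigr)^{2/d}&\text{if }\mu=-1.\end{cases}
\end{equation}
Our purpose is to give a short proof of the following result.

\begin{theorem}\label{T:main}
Let $d\geq3$ and $\mu=\pm1$. Let $u_0\in L^2_x(\R^d)$ be radial, with mass $M$, and assume $M<M(Q)$ if $\mu=-1$.
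Then the maximal-lifespan solution of \eqref{nls} with data $u_0$ is global, blows up in neither time direction, and scatters. Moreover,
\begin{equation}\label{main bound}
S_\R(u)\leq C_d\,\delta(M)^{-2}M^{1+\frac2d}(1+M)^{\frac6d}.
\end{equation}
\end{theorem}

Apart from the explicit bound \eqref{main bound}, this is the main theorem of Killip, Visan, and Zhang \cite{KVZ}; the defocusing case
is due to Tao, Visan, and Zhang \cite{TVZ}. The proof in \cite{KVZ} follows the two-dimensional work of Killip, Tao, and Visan \cite{KTV}
and the strategy of Kenig and Merle \cite{KM}. It starts from a minimal blowup solution \cite{TVZ:min}, reduces to three scenarios,
and proves additional regularity in each, after which the energy and virial identities give a contradiction.

For $d\geq4$, Li and Zhang \cite{LZ} removed the division into scenarios, while keeping the minimal solution and the additional
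regularity. Dodson \cite{D:defoc,D:foc} removed the symmetry assumption, which we do not attempt here, by proving long-time Strichartz
and frequency-localized interaction Morawetz estimates for the minimal solution. All these proofs go by contradiction and
compactness, and we know of no earlier polynomial bound such as \eqref{main bound}. For related problems, proofs without concentration
compactness have been given by Dodson and Murphy \cite{DM} (the cubic equation on $\R^3$ with radial $H^1_x$ data) and by
Wang \cite{Wang} (the defocusing cubic equation in $L^2_x(\R^2)$, using a modified energy and bilinear virial identities).

Besides Theorem~\ref{T:local} and textbook analysis, we use only the next two classical results. The second follows from the
first, the local theory in $H^1_x$, and conservation of the energy
$$
E(u):=\int_{\R^d}\tfrac12|\nabla u|^2+\mu\tfrac d{2(d+2)}|u|^{\frac{2(d+2)}d}\,dx.
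$$
It carries no information about scattering.

\begin{theorem}[Sharp Gagliardo--Nirenberg, \cite{Weinstein}]\label{T:GN}
For every $f\in H^1_x(\R^d)$,
$$
\tfrac d{d+2}\int_{\R^d}|f|^{\frac{2(d+2)}d}\,dx\leq\Bigl(\frac{M(f)}{M(Q)}\Bigr)^{\frac2d}\int_{\R^d}|\nabla f|^2\,dx.
$$
\end{theorem}

\begin{theorem}[Finite-energy solutions, \cite{GV,Weinstein,Caz}]\label{T:H1}
If $u_0\in H^1_x(\R^d)$ and $\delta(M(u_0))>0$, then the solution with data $u_0$ is global, belongs to
$C(\R;H^1_x)\cap C^1(\R;H^{-1}_x)$, and satisfies \eqref{nls} in $H^{-1}_x$.
\end{theorem}

\subsection{Outline of the proof}
Let
$$
A:=-i\bigl(x\cdot\nabla+\tfrac d2\bigr)
$$
be the generator of dilations. The virial identity \cite{Glassey} reads $\partial_t\langle u,Au\rangle=4E(u)$. Below the threshold,
its right-hand side is coercive. The difficulty is that $\langle u,Au\rangle$ is not controlled by the mass. Truncating in space and
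in frequency repairs this, but breaks the scaling symmetry, and one must then keep track of the scale at which the solution lives.

We truncate in the spectrum of $A$ instead, which respects scaling. For a suitable positive function $\phi$ of linear growth, set
$$
v:=\bigl(1+\phi(A)\bigr)^{-1}u.
$$
Then $\langle u,Av\rangle$ is bounded by a multiple of the mass, and
\begin{equation}\label{scheme}
\tfrac12\partial_t\langle u,Av\rangle=2E(v)+\mathcal G+\Im\langle F(u)-F(v),Av\rangle,
\end{equation}
where $\mathcal G$ is an explicit non-negative quadratic form in $v$. Since $M(v)\leq M(u)$, the energy $E(v)$ controls one
derivative of $v$. We choose $\phi$ so that $\mathcal G$ controls a further $\frac1d$ derivatives in the variable $\log|x|$. For radial
functions, this is just what one-dimensional Sobolev embedding requires in order to put $Av$ and $u-v$ in $L^{2d/(d-2)}_x$.
H\"older's inequality then shows that the first two terms in \eqref{scheme} absorb the third, once the coefficients in $\phi$ are
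chosen suitably small. Integrating in time gives \eqref{main bound}.

Several of these ingredients are borrowed. Functions of $A$ and the Mellin transform were used to separate incoming from outgoing
waves by Mourre \cite{Mourre} and Perry \cite{Perry}. The closest precedent for our functional is due to Soffer \cite{Soffer}, who showed
that the bounded observable $\tanh(A/R)$ is monotone under the free flow and certain linear perturbations of it, computing the commutator
through the shifts $A\mapsto A\pm i$. Lemma~\ref{L:kinetic} is that computation for a different function. Liu and Soffer \cite{LS}
applied such observables to the asymptotics of radial nonlinear solutions that are bounded in $H^1_x$. That local smoothing controls the
$L^2_tL^{2d/(d-2)}_x$ norm of radial functions was observed by Vilela \cite{Vilela} and is central to \cite{TVZ}. Working with the energy
of a smoothed copy of $u$ is the idea of the $I$-method \cite{CKSTT}. What we add is the choice of $\phi$ and the splitting
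\eqref{scheme}, which make the nonlinear estimate close at each fixed time using only the mass.

Section~\ref{S:linear} sets up the functional calculus for $A$, Section~\ref{S:B} constructs $\phi$, and Section~\ref{S:mono} proves the
monotonicity formula and Theorem~\ref{T:main}.

\section{Notation and linear estimates}\label{S:linear}

\subsection{Some notation}
Constants implicit in $\lesssim$, $\gtrsim$, and $\sim$ depend on $d$ alone. We write $\langle f,g\rangle:=\int_{\R^d}f\bar g\,dx$,
and use the same symbol for the pairing of $H^{-1}_x$ with $H^1_x$. The norm of $L^q_x(\R^d)$ is $\|\cdot\|_q$, and
$$
\langle k\rangle:=(1+k^2)^{1/2},\qquad p:=\tfrac{2(d+2)}d,\qquad 2^*:=\tfrac{2d}{d-2},\qquad \nu:=\tfrac{d-2}2\geq\tfrac12.
$$
The subscript `rad' denotes the radial subspace, and radial functions are also regarded as functions of $r=|x|$. Since $d\geq3$, the
space $\mathcal D$ of radial functions in $C^\infty_c(\R^d\setminus\{0\})$ is dense in $H^1_\rad$. The Fourier transform on the line is
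$\hat g(k):=(2\pi)^{-1/2}\int_\R e^{-iky}g(y)\,dy$.

\subsection{The Mellin transform}
We pass to the Emden--Fowler variable $y=\log r$. For radial $f$, define
$$
Vf(y):=|S^{d-1}|^{\frac12}e^{\frac{d}2y}f(e^y)\qquad\text{and}\qquad Wf(y):=e^{-y}Vf(y).
$$
A change of variables shows that $V:L^2_\rad\to L^2(\R)$ is unitary and that
\begin{equation}\label{change}
\|f\|_{2^*}\sim\|Wf\|_{L^{2^*}(\R)}.
\end{equation}
Moreover, with derivatives of $f$ taken as distributions on $\R^d\setminus\{0\}$,
\begin{equation}\label{intertwine}
V(Af)=-i\partial_yVf,\qquad V(\partial_rf)=(\partial_y-\nu)Wf,\qquad V(f/r)=Wf.
\end{equation}
The Mellin transform of $f$ is $\tilde f(z):=(2\pi)^{-1/2}\int_\R e^{-izy}Vf(y)\,dy$. We need it on the two edges of the strip
$$
\Sigma:=\{z\in\C:-1\leq\Im z\leq0\},
$$
where it is given by
$$
\tilde f(k)=\widehat{Vf}(k)\qquad\text{and}\qquad\tilde f(k-i)=\widehat{Wf}(k),\qquad k\in\R.
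$$
These formulas define it whenever $Vf$, respectively $Wf$, lies in $L^2(\R)$.

\begin{lemma}[Sobolev norms]\label{L:mellin}
A function $f\in L^2_\rad$ belongs to $H^1_x(\R^d)$ if and only if $Wf\in H^1(\R)$. For $f,g\in H^1_\rad$ we have
\begin{gather}
\langle\nabla f,\nabla g\rangle=\int_\R(k^2+\nu^2)\,\tilde f(k-i)\,\overline{\tilde g(k-i)}\,dk,\label{dirichlet}\\
\|f\|_{2^*}\lesssim\bigl\|\langle k\rangle^{\frac1d}\tilde f(k-i)\bigr\|_{L^2_k}.\label{sobolev}
\end{gather}
\end{lemma}

\begin{proof}
For $f,g\in\mathcal D$, the identity \eqref{dirichlet} follows from \eqref{intertwine} and Plancherel. By density, $W$ maps $H^1_\rad$
boundedly into $H^1(\R)$ and \eqref{dirichlet} holds on all of $H^1_\rad$.

Conversely, suppose that $f\in L^2_\rad$ and $Wf\in H^1(\R)$. By \eqref{intertwine}, both $\partial_rf$ and $f/r$ are square integrable on
$\R^d\setminus\{0\}$. If $\chi\in C^\infty_c(\R^d)$ equals one near the origin, then the functions $(1-\chi(nx))f(x)$ are bounded in
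$H^1_x$ and converge to $f$ in $L^2_x$. Hence $f\in H^1_x$.

Finally, $\frac1{2^*}=\frac12-\frac1d$, so \eqref{sobolev} follows from \eqref{change} and the embedding
$H^{1/d}(\R)\subset L^{2^*}(\R)$.
\end{proof}

\subsection{Functions of the dilation generator}
For a bounded function $h$ on $\R$, define $h(A)$ on $L^2_\rad$ by
$$
\widetilde{h(A)f}(k):=h(k)\tilde f(k).
$$
The notation is justified by \eqref{intertwine}. This operator has norm at most $\sup_\R|h|$, and it is self-adjoint if $h$ is real on $\R$.

\begin{lemma}[Analytic multipliers]\label{L:mult}
Let $h$ be holomorphic near $\Sigma$ and bounded on $\Sigma$. Then $h(A)$ is bounded on $H^1_\rad$, and for $f\in H^1_\rad$,
\begin{equation}\label{shift}
\widetilde{h(A)f}(k-i)=h(k-i)\tilde f(k-i).
\end{equation}
\end{lemma}

\begin{proof}
Let $f\in\mathcal D$. Then $Vf\in C^\infty_c(\R)$, so $\tilde f$ is entire and decays rapidly in $\Sigma$. By Fourier inversion and
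Cauchy's theorem,
$$
\sqrt{2\pi}\,[Vh(A)f](y)=\int_\R e^{iky}h(k)\tilde f(k)\,dk=e^y\int_\R e^{iky}h(k-i)\tilde f(k-i)\,dk.
$$
Dividing by $e^y$ gives \eqref{shift}. Lemma~\ref{L:mellin} now shows that $h(A)f\in H^1_x$ and
$\|\nabla h(A)f\|_2\leq\sup_\Sigma|h|\cdot\|\nabla f\|_2$. Both claims extend to $H^1_\rad$ by density.
\end{proof}

\section{A bounded virial operator}\label{S:B}

Let $0<b\leq a\leq1$ be parameters, to be fixed in \eqref{choice}. For $|\Im z|<2$ the number $4+z^2$ has positive real part, so
principal branches define holomorphic functions
\begin{equation}\label{phi}
\lambda(z):=(4+z^2)^{\frac12}\qquad\text{and}\qquad\phi(z):=a\,\lambda(z)^{\frac2d}+b\,\lambda(z).
\end{equation}
Both are positive on $\R$. The second term of $\phi$ makes the virial bounded, and the first supplies the gain of $\frac1d$ derivatives.

\begin{lemma}[Symbol estimates]\label{L:symbol}
The functions $1/(1+\phi(z))$ and $z/(1+\phi(z))$ are holomorphic near $\Sigma$. On $\Sigma$ they are bounded by $1$ and $\sqrt2/b$,
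respectively. For $z=k-i$ with $k\in\R$,
\begin{equation}\label{symbol}
|\phi(z)|\lesssim a\langle k\rangle^{\frac2d}+b\langle k\rangle
\qquad\text{and}\qquad
\Im\bigl(\bar z\,\phi(z)\bigr)\geq\tfrac a3\langle k\rangle^{\frac2d}.
\end{equation}
\end{lemma}

\begin{proof}
For $|\Im z|<2$ we have $|\arg\lambda|<\frac\pi4$, and therefore $\Re\phi\geq b|\lambda|/\sqrt2$. If $z\in\Sigma$ and $k=\Re z$, then
$3+k^2\leq|4+z^2|\leq5+k^2$, so that
$$
|z|\leq\langle k\rangle\leq|\lambda(z)|\leq\sqrt5\,\langle k\rangle.
$$
This proves everything except the lower bound in \eqref{symbol}.

Since $\phi(-\bar z)=\overline{\phi(z)}$, both sides of that bound are even in $k$. By continuity we may take $k>0$. Write
$z=k-i=|z|e^{-i\theta}$, so that $0<\theta<\frac\pi2$ and $|z|\sin\theta=1$. As $\lambda^2=3+k^2-2ik$, we have
$\lambda=|\lambda|e^{-i\omega}$ with $0<\omega<\frac\pi4$ and
$$
\tan\omega\leq\tfrac12\tan2\omega=\frac k{3+k^2}\leq\frac1k=\tan\theta.
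$$
Thus $\omega\leq\theta$. The sine is increasing and concave on $[0,\frac\pi2]$, so for $0<\alpha\leq1$,
$$
\Im(\bar z\lambda^\alpha)=|z||\lambda|^\alpha\sin(\theta-\alpha\omega)
\geq|z||\lambda|^\alpha\sin\bigl((1-\alpha)\theta\bigr)\geq(1-\alpha)|\lambda|^\alpha.
$$
We apply this with $\alpha=1$ and with $\alpha=\frac2d\leq\frac23$.
\end{proof}

Our substitute for $A$ is the operator
\begin{equation}\label{B}
B:=\frac A{1+\phi(A)}.
\end{equation}

\begin{corollary}[Properties of $B$]\label{C:B}
The operator $B$ is self-adjoint on $L^2_\rad$, with norm at most $\sqrt2/b$, and it is bounded on $H^1_\rad$. If $u\in H^1_\rad$ and
$v:=(1+\phi(A))^{-1}u$, then
$$
v\in H^1_\rad,\qquad M(v)\leq M(u),\qquad Bu=Av\ \text{ on }\R^d\setminus\{0\},
$$
and on the line $z=k-i$ we have
\begin{equation}\label{uv}
\tilde u(z)=\bigl(1+\phi(z)\bigr)\tilde v(z)\qquad\text{and}\qquad\widetilde{Bu}(z)=z\,\tilde v(z).
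\end{equation}
\end{corollary}

\begin{proof}
On the real line $\widetilde{Bu}(k)=k\tilde v(k)$, so $Bu=Av$ by \eqref{intertwine}. The other claims follow from
Lemmas~\ref{L:mult} and~\ref{L:symbol}.
\end{proof}

\section{The monotonicity formula}\label{S:mono}

We now state the main estimate and deduce Theorem~\ref{T:main} from it.

\begin{theorem}[Monotonicity]\label{T:mono}
Let $u$ be a solution of \eqref{nls} with data in $H^1_\rad$ and mass $M$, where $\delta:=\delta(M)>0$. There is a choice of $a$ and $b$,
depending only on $d$, $\mu$, and $M$, for which $P(t):=\langle u(t),Bu(t)\rangle$ is a real-valued $C^1$ function on $\R$ satisfying
\begin{equation}\label{mono}
|P(t)|\lesssim\delta^{-1}M(1+M)^{\frac6d}\qquad\text{and}\qquad P'(t)\gtrsim\delta\,\|u(t)\|_{2^*}^2.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose first that $u_0\in H^1_\rad$. H\"older's inequality gives $\|u(t)\|_p^p\leq M^{2/d}\|u(t)\|_{2^*}^2$, so by \eqref{mono},
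$$
S_{[-T,T]}(u)\lesssim\delta^{-1}M^{\frac2d}\bigl(P(T)-P(-T)\bigr)\lesssim\delta^{-2}M^{1+\frac2d}(1+M)^{\frac6d}
$$
for every $T>0$. This proves \eqref{main bound} for such data.

Now let $u_0\in L^2_\rad$, and let $I$ be the maximal lifespan of $u$. The data $e^{\Delta/n}u_0$ lie in $H^1_\rad$, have mass at most $M$,
and converge to $u_0$ in $L^2_x$. The right-hand side of \eqref{main bound} increases with $M$, so it bounds $S_\R(u_n)$ for each of the
corresponding solutions $u_n$. By Theorem~\ref{T:local}, $u_n\to u$ in $C^0_tL^2_x$ on compact subsets of $I$, and hence almost everywhere
on $I\times\R^d$ along a subsequence. By Fatou's lemma, $S_I(u)$ obeys the same bound. In particular it is finite, so
Theorem~\ref{T:local} shows that $I=\R$ and that $u$ scatters.
\end{proof}

Theorem~\ref{T:mono} rests on three fixed-time estimates. In these, $u$ is any element of $H^1_\rad$ whose mass $M$ satisfies
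$\delta=\delta(M)>0$, the function $v$ is as in Corollary~\ref{C:B}, and
$$
X:=\bigl\|\langle k\rangle^{1+\frac1d}\tilde v(k-i)\bigr\|_{L^2_k},\qquad
Y:=\|\nabla v\|_2\sim\bigl\|\langle k\rangle\tilde v(k-i)\bigr\|_{L^2_k}.
$$
Both are finite: since $Bu\in H^1_\rad$, \eqref{dirichlet} and \eqref{uv} give $\langle k\rangle^2\tilde v(k-i)\in L^2_k$.

\begin{lemma}[The kinetic term]\label{L:kinetic}
We have $\Im\langle\nabla u,\nabla Bu\rangle\geq Y^2+\frac a{12}X^2$.
\end{lemma}

\begin{proof}
Write $z=k-i$, so that $\Im\bar z=1$. By \eqref{dirichlet} and \eqref{uv},
$$
\Im\langle\nabla u,\nabla Bu\rangle=\int_\R(k^2+\nu^2)\Bigl[1+\Im\bigl(\bar z\phi(z)\bigr)\Bigr]|\tilde v(z)|^2\,dk.
$$
The first term in the bracket contributes exactly $Y^2$. For the second, we use \eqref{symbol} and
$k^2+\nu^2\geq\frac14\langle k\rangle^2$.
\end{proof}

\begin{lemma}[The potential term]\label{L:potential}
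We have
$$
\Im\langle F(v),Bu\rangle=\mu\tfrac d{d+2}\|v\|_p^p\geq-(1-\delta)Y^2.
$$
\end{lemma}

\begin{proof}
Both $v$ and $Av=Bu$ lie in $H^1_x\subset L^p_x$. Hence $|v|^p$ and $x\cdot\nabla|v|^p$ are integrable, and
\begin{align*}
\Im\langle F(v),Av\rangle&=\Re\int_{\R^d}F(v)\bigl(x\cdot\nabla\bar v+\tfrac d2\bar v\bigr)\,dx\\
&=\mu\int_{\R^d}\tfrac1p\,x\cdot\nabla|v|^p+\tfrac d2|v|^p\,dx=\mu\bigl(\tfrac d2-\tfrac dp\bigr)\|v\|_p^p.
\end{align*}
The integration by parts produces no boundary terms, because $r^d|v(r)|^p$ belongs to $W^{1,1}(\R)$ as a function of $\log r$.
Since $\frac d2-\frac dp=\frac d{d+2}$, this is the stated identity. The inequality is trivial if $\mu=1$. If $\mu=-1$, it follows
from Theorem~\ref{T:GN} and $M(v)\leq M$.
\end{proof}

\begin{lemma}[The error term]\label{L:error}
We have
\begin{equation}\label{pieces}
\|Bu\|_{2^*}\lesssim X\qquad\text{and}\qquad\|u-v\|_{2^*}\lesssim aY+bX.
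\end{equation}
Consequently, there is a constant $C_0\geq1$, depending only on $d$, such that
$$
\bigl|\langle F(u)-F(v),Bu\rangle\bigr|\leq K\bigl(aXY+bX^2\bigr),\qquad\text{where }K:=C_0(1+M)^{\frac2d}.
$$
\end{lemma}

\begin{proof}
The first bound in \eqref{pieces} follows from \eqref{sobolev}, \eqref{uv}, and $|k-i|=\langle k\rangle$. By \eqref{uv}, the Mellin
transform of $u-v$ is $\phi\tilde v$. So \eqref{sobolev} and \eqref{symbol} give
$$
\|u-v\|_{2^*}\lesssim a\bigl\|\langle k\rangle^{\frac3d}\tilde v(k-i)\bigr\|_{L^2_k}+bX\lesssim aY+bX,
$$
because $d\geq3$. Finally, $|F(u)-F(v)|\lesssim(|u|+|v|)^{4/d}|u-v|$ pointwise. As $\frac2d+\frac2{2^*}=1$, H\"older's inequality yields
$$
\bigl|\langle F(u)-F(v),Bu\rangle\bigr|\lesssim\bigl(\|u\|_2+\|v\|_2\bigr)^{\frac4d}\|u-v\|_{2^*}\|Bu\|_{2^*}
\lesssim M^{\frac2d}(aY+bX)X,
$$
as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:mono}]
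With $K$ as in Lemma~\ref{L:error}, we choose
\begin{equation}\label{choice}
a:=\frac\delta{24K^2}\qquad\text{and}\qquad b:=\frac a{48K}.
\end{equation}
Corollary~\ref{C:B} and conservation of mass show that $P$ is real and that
$|P(t)|\leq\sqrt2M/b\lesssim\delta^{-1}K^3M$. This is the first estimate in \eqref{mono}.

Since $B$ is self-adjoint,
$$
P(s)-P(t)=\Re\bigl\langle u(s)-u(t),\,B(u(s)+u(t))\bigr\rangle.
$$
By Theorem~\ref{T:H1} and Corollary~\ref{C:B}, $u\in C^1(\R;H^{-1}_x)$ and $Bu\in C(\R;H^1_x)$. Hence $P$ is $C^1$, with
$P'=2\Re\langle u_t,Bu\rangle$. Substituting $u_t=i\Delta u-iF(u)$, we find
$$
\tfrac12P'=\Im\langle\nabla u,\nabla Bu\rangle+\Im\langle F(v),Bu\rangle+\Im\langle F(u)-F(v),Bu\rangle.
$$
Lemmas~\ref{L:kinetic}, \ref{L:potential}, and \ref{L:error}, applied to $u(t)$, therefore give
$$
\tfrac12P'\geq\delta Y^2+\tfrac a{12}X^2-KaXY-KbX^2.
$$
By \eqref{choice}, we have $Kb=\frac a{48}$ and
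$$
KaXY\leq\tfrac\delta2Y^2+\tfrac{K^2a^2}{2\delta}X^2=\tfrac\delta2Y^2+\tfrac a{48}X^2.
$$
It follows that
$$
P'\geq\delta Y^2+\tfrac a{12}X^2.
$$
On the other hand, \eqref{sobolev} and \eqref{pieces} give $\|u\|_{2^*}\leq\|v\|_{2^*}+\|u-v\|_{2^*}\lesssim Y+bX$.
Since $\delta b^2\leq a$, we conclude that $\delta\|u\|_{2^*}^2\lesssim\delta Y^2+aX^2\lesssim P'$.
\end{proof}

\begin{remark}
Radial symmetry is essential in \eqref{sobolev}, where $L^{2^*}_x$ is reached with $\frac1d$ derivatives instead of one.
The hypothesis $d\geq3$ gives $\nu>0$, the strict inequality $\frac2d<1$ in Lemma~\ref{L:symbol}, and $\frac3d\leq1$ in
Lemma~\ref{L:error}. The argument therefore covers neither the two-dimensional theorem of \cite{KTV} nor the non-radial theorems of
\cite{D:defoc,D:foc}.
\end{remark}

\end{document}
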